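\documentclass[12pt]{amsart}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{ex}{Example}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\CF}{\mathcal F}
\newcommand{\CG}{\mathcal G}
\newcommand{\CR}{\mathcal R}
\newcommand{\one}{\mathbf 1}
\newcommand{\Poi}{\operatorname{Poi}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}
\title[Random walk on random walks]{Hellinger processes and the law of large numbers for random walk on random walks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study a uniformly elliptic random walk on $\ZZ^d$ whose steps are governed by a Poisson system of independent moving particles. We prove that it satisfies the strong law of large numbers, with a deterministic velocity, in every dimension and at every density. A law of large numbers at every density was previously known for $d\ge5$. For $d\geq3$ we also show that the environment seen from the walker has an invariant measure equivalent to the Poisson law. The main tool is the predictable Hellinger process, which Johansson, \"Oberg and Pollicott used to prove uniqueness of $g$-measures.
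\end{abstract}
\maketitle

\section{Introduction}\noindent
Let $p$ be a probability on $\ZZ^d$ with mean zero, non-singular covariance matrix and a finite exponential moment, and let $\rho>0$. At time $0$ we place independent Poisson numbers of particles, with mean $\rho$, at the sites of $\ZZ^d$. The particles then perform independent random walks with step law $p$. Write $\eta_n(x)$ for the number of particles at $x$ at time $n$. Each $\eta_n$ has the same product Poisson law $\pi$. Simple random walks are included, whether lazy, non-lazy or in continuous time.

Let $\CR\subset\ZZ^d$ be finite and let $\alpha(j,\cdot)$, $j\ge0$, be probabilities on $\CR$ such that
\begin{equation}\label{ell}
\alpha(j,e)\ge\kappa>0\qquad\text{for all } j\geq 0,\ e\in\CR .
\end{equation}
The \emph{random walk on random walks} starts at $X_0=0$ and, given the environment $\eta$, moves from $X_n$ to $X_n+e$ with probability $\alpha(\eta_n(X_n),e)$. We write $\PP$ for the joint law of the particles and the walker. The first question about this model is whether $X_n/n$ converges to a constant. The difficulty is that particles are conserved, so the environment mixes slowly and non-uniformly.

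Den Hollander, Kesten and Sidoravicius \cite{HKS} studied the velocity at high density. Hil\'ario, den Hollander, dos Santos, Sidoravicius and Teixeira \cite{HHSST} proved limit theorems for $d=1$ at high density under a drift condition, and these were extended to $d\ge2$ by Blondel, Hil\'ario, dos Santos, Sidoravicius and Teixeira \cite{BHSST}. For nearest-neighbour walks on $\ZZ$ which only distinguish occupied from empty sites, Hil\'ario, Kious and Teixeira \cite{HKT} used monotonicity to obtain the law of large numbers at all but at most two densities. The sharpness theorem of Conchon-Kerjan, Kious and Rodriguez \cite{CKR} leaves at most one exceptional density. The work closest to ours is that of Bethuelsen and V\"ollering \cite{BV}, who proved a law of large numbers at every density when $d\ge5$, and a central limit theorem when $d\ge 9$. To our knowledge, the dimensions $2$, $3$ and $4$ have remained open outside perturbative regimes, as has the general case in dimension one.

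In this paper we prove the law of large numbers for all $d\ge1$, all $\rho>0$ and all rules satisfying \eqref{ell} (Theorem \ref{main}). For $d\ge3$ we also construct an invariant measure, equivalent to $\pi$, for the environment seen from the walker (Theorem \ref{exist}).

Our starting point is the method of Johansson, \"Oberg and Pollicott \cite{JOP}. They compare two chains with different pasts by summing the squared Hellinger distances between the one-step predictions. When the sum is finite the futures cannot be told apart with certainty, and this rules out two different ergodic behaviours. In our model a rough count suggests that the observations older than $n$ can change the next prediction by $\sum_{k>n}k^{-d/2}$. This is summable for $d\ge5$ and square summable for $d\ge4$. To reach $d=3$ and $d=2$ we estimate the Hellinger process along typical pasts, where the contributions of the old observations are orthogonal. For $d=2$ we also use that a ballistic walker meets only a small fraction of the distant particles. For $d=1$ the Hellinger estimate is replaced by a crossing argument.

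\section{A predictable bound for the variation distance}

For probabilities $\mu,\nu$ we put $\|\mu-\nu\|=\sup_A|\mu(A)-\nu(A)|$. On a countable set the Hellinger distance is given by $H^2(\mu,\nu)=\sum(\sqrt\mu-\sqrt\nu)^2$. Recall that $H^2\le2\|\mu-\nu\|$, and that $\|\mu-\nu\|^2\le1-a^2$, where $a=\sum\sqrt{\mu\nu}=1-H^2/2$ is the affinity.

Let $S$ be countable. For each word $w\in S^n$, $0\le n<M$, let $K(\cdot|w)$ and $\tilde K(\cdot|w)$ be probabilities on $S$. They define laws $P$ and $\tilde P$ on $S^M$. The final value of the \emph{Hellinger process} is
$$B=\sum_{n<M}H^2\big(K(\cdot|w_0\dots w_{n-1}),\tilde K(\cdot|w_0\dots w_{n-1})\big).$$
We need a quantitative form of the criterion used in \cite{JOP}. Bounds of this kind go back to Kabanov, Liptser and Shiryaev \cite{KLS}; see also \cite[Chapter V]{JS}. We include the short proof.

\begin{lem}\label{hell}
For every $b>0$ we have $\|P-\tilde P\|\le P(B>b)+2\sqrt b$.
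\end{lem}

\begin{proof}
Let $P'$ be the law which uses $\tilde K$ as long as the partial sum of $B$, including the current term, is at most $b$, and uses $K$ afterwards. Let $d(w)$ be the squared Hellinger distance between the kernels of $P$ and $P'$ at $w$. Along any word these numbers add up to at most $b$. The affinities $a_n=\sum_{w\in S^n}\sqrt{P[w]P'[w]}$ satisfy
$$a_n-a_{n+1}=\frac12\sum_{w\in S^n}\sqrt{P[w]P'[w]}\,d(w)\le\frac14\sum_{w\in S^n}(P[w]+P'[w])\,d(w).$$
Hence $1-a_M\le b/2$ and $\|P-P'\|\le\sqrt b$. Since $P'$ and $\tilde P$ agree on $\{B\le b\}$, we also have $\|P'-\tilde P\|\le P'(B>b)\le P(B>b)+\sqrt b$.
\end{proof}

The individual terms of $B$ will be estimated as follows.

\begin{lem}\label{poi}
Let $\sigma$ be the law of an independent sum of a Poisson variable and finitely many Bernoulli variables with means $b_i$. If $\sigma$ has mean $m$ and $\lambda>0$, then
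$$H^2(\sigma,\Poi(\lambda))\le4\sum_ib_i^2+\frac{2(m-\lambda)^2}{\lambda}.$$
\end{lem}

\begin{proof}
Le Cam's inequality \cite{LC} states that $\|\sigma-\Poi(m)\|\le\sum b_i^2$. The affinity of $\Poi(m)$ and $\Poi(\lambda)$ is $\exp(-(\sqrt m-\sqrt\lambda)^2/2)$, so their squared distance is at most $(\sqrt m-\sqrt\lambda)^2\le(m-\lambda)^2/\lambda$. Now use the triangle inequality for $H$.
\end{proof}

\section{Memory of the environment and comparison of walks}

We fix some notation. Let $R$ be a positive integer with $|e|\le R$ for all $e\in\CR$, and fix $e_0\in\CR$. We realise the step at time $n$ as a function of $\eta_n(X_n)$ and $U_n$, where the $U_n$ are uniform on $[0,1]$ and independent of each other and of the particles. By \eqref{ell} we may arrange that the step is $e_0$ whenever $U_n\le\kappa$. A path from the origin is identified with its sequence of steps $\omega\in\Omega=\CR^{\ZZ_+}$. The shift on $\Omega$ is $\theta$, and $\mu$ is the law of the walker on $\Omega$. We write $\ip fg=\sum_yf(y)g(y)$. Constants $C$ depend only on the model.

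Let $p_n$ be the $n$-fold convolution of $p$. The bound $p_n(z)\le C(1+n)^{-d/2}$ is standard, and it gives $\|p_n\|_2^2\le C(1+n)^{-d/2}$. For $d\ge2$ it also gives
\begin{equation}\label{heat}
p_n(z)\le\frac{C}{1+n+|z|^2}.
\end{equation}
Indeed, to reach $z\ne0$ one half of the walk must cover distance $|z|/2$, which has probability at most $Cn/|z|^2$, and the other half must then take a prescribed value.

We shall repeatedly use the following fact. The event that the walker follows a given path $x_0,\dots,x_n$ is determined by the $U_k$ and by the particles that visit one of the points $(x_k,k)$, $k<n$. Therefore, given the history of the walker and any information about the particles it has met, the other particles have their original law conditioned to avoid these points. In particular, a Poisson process of trajectories remains a Poisson process, restricted to the trajectories that avoid them.

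\subsection*{What the walker knows}
A \emph{cloud} $(u;q_1,\dots,q_I)$ is a random configuration consisting of a Poisson field of \emph{anonymous} particles with intensity $u:\ZZ^d\to[0,\rho]$, together with finitely many \emph{numbered} particles with laws $q_1,\dots,q_I$, all independent. We define its \emph{bias} $\varphi$ and its \emph{defect} $V\ge0$ by
$$\varphi=u+\sum_iq_i-\rho,\qquad V^2=\varphi^2+\sum_iq_i^2.$$

Number the particles in the order in which the walker first meets them, breaking ties at random. Let $\CF_n$ be generated by the variables $U_k$ and the lists of the numbers of the particles found at $(X_k,k)$, for $k<n$. Then $X_0,\dots,X_n$ are $\CF_n$-measurable.

Given $\CF_n$, the configuration $\eta_n$ is a cloud $(u_n;q_{1,n},\dots,q_{I_n,n})$. This follows by induction from $u_0=\rho$, $I_0=0$. The observation at $x=X_n$ sets $u_n(x)$ to zero and creates $Y\sim\Poi(u_n(x))$ new numbered particles with law $\one_x$. It replaces $q_{i,n}$ by $\one_x$ if particle $i$ is at $x$, and otherwise by the law $\bar q_{i,n}$ obtained by conditioning $q_{i,n}$ to avoid $x$. After this, all these functions are convolved with $p$.

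For $s\ge0$ it follows that $\eta_{N+s}$, given $\CF_N$, is the cloud with data $p_s*u_N$ and $p_s*q_{i,N}$. Let $V_{N,s}$ be its defect.

\begin{lem}\label{memory}
If $d\ge2$ and $2<r\le\infty$, then for all $N,s\ge0$,
$$\EE\|V_{N,s}\|_r^2\le C_r(1+s)^{-(1-2/r)}.$$
If $d\ge3$, then also $\EE\|V_{N,s}\|_2^2\le C(1+s)^{1-d/2}$.
\end{lem}

\begin{proof}
Let $\varphi_n$ be the bias at time $n$, put $q_{i,n}=0$ for $i>I_n$, and consider the function $D_n=(\varphi_n,q_{1,n},q_{2,n},\dots)$ from $\ZZ^d$ to the Hilbert space $\ell^2$. Then $V_{N,s}=|p_s*D_N|$ and $D_0=0$. The update rule reads $D_{n+1}=p*(D_n+\Delta_n)$. With $x=X_n$, the components of $\Delta_n$ are
\begin{align*}
\Delta_n^i&=\big(\one\{i\text{ is at }x\}-q_{i,n}(x)\big)(\one_x-\bar q_{i,n}) &&\text{for }1\le i\le I_n,\\
\Delta_n^i&=\one_x &&\text{for }I_n<i\le I_n+Y,\\
\Delta_n^0&=(Y-u_n(x))\one_x+\textstyle\sum_{i=1}^{I_n}\Delta_n^i ,
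\end{align*}
and the others vanish. (If $q_{i,n}(x)=1$, then $\Delta_n^i=0$.) Given $\CF_n$, the summands of $\Delta_n^0$ are independent and centred. Moreover $\|p_k*(\one_x-\bar q_{i,n})\|_2\le2\|p_k\|_2$. Therefore
$$\EE\big(\|p_k*\Delta_n\|_2^2\,\big|\,\CF_n\big)\le8\|p_k\|_2^2\Big(u_n(x)+\sum_iq_{i,n}(x)\Big).$$
The last factor is $\EE(\eta_n(X_n)|\CF_n)$. Put $a_N=\max_{n\le N}\EE\,\eta_n(X_n)$, which is finite because $X_n$ takes finitely many values. We obtain
\begin{equation}\label{innov}
\EE\|p_k*\Delta_n\|_2^2\le Ca_N(1+k)^{-d/2},\qquad n\le N.
\end{equation}

For $n<n'$ and any $k,k'$, the expected inner product of $p_k*\Delta_n$ and $p_{k'}*\Delta_{n'}$ is zero. Indeed, $\Delta_n$ is $\CF_{n'}$-measurable and its components with $i>I_{n'}$ vanish, while $\EE(\Delta^i_{n'}|\CF_{n'})=0$ for $0\le i\le I_{n'}$. Thus
\begin{equation}\label{expand}
p_s*D_N=\sum_{n<N}p_{s+N-n}*\Delta_n
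\end{equation}
is an orthogonal sum.

Let $W_j$ be the sum of the terms with $2^j\le s+N-n<2^{j+1}$. It vanishes unless $2^{j+1}>s+1$. Factor out $m=\lfloor2^{j-1}\rfloor$ convolutions to write $W_j=p_m*W_j'$. There are at most $2^j$ terms in $W_j'$, and each retains at least $2^{j-1}$ convolutions. By orthogonality, \eqref{innov} and $d\ge2$, we get $\EE\|W_j'\|_2^2\le Ca_N$. Now
$$\|W_j\|_2\le\|W_j'\|_2,\qquad\|W_j\|_\infty\le\|p_m\|_2\|W_j'\|_2\le C2^{-j/2}\|W_j'\|_2,$$
so $\|W_j\|_r\le C2^{-j(1/2-1/r)}\|W_j'\|_2$. Summing over $j$ with Minkowski's inequality gives
\begin{equation}\label{withA}
\EE\|V_{N,s}\|_r^2\le C_r\,a_N(1+s)^{-(1-2/r)}.
\end{equation}

It remains to bound $a_N$. For $n\le N$, the case $r=\infty$, $s=0$ of \eqref{withA} yields
$$\EE\,\eta_n(X_n)=\rho+\EE\,\varphi_n(X_n)\le\rho+C\sqrt{a_N}.$$
Thus $a_N\le\rho+C\sqrt{a_N}$, and $a_N$ is bounded uniformly in $N$. This proves the first assertion. The second follows by summing \eqref{innov} in \eqref{expand}.
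\end{proof}

\subsection*{A walker started in a cloud}
Given a fixed path $(x_n)\in\Omega$, let $k_n(y)$ be the probability that a $p$-walk started at $(y,0)$ meets the path for the first time at time $n$. Put
$$h_n=k_0+\dots+k_n,\qquad h_{-1}=0,\qquad h=\lim_n h_n .$$
The functions $k_n$ and $h_n$ depend only on $x_0,\dots,x_n$. Since $k_n(y)\le p_n(x_n-y)$, we have $\sum_yk_n(y)\le1$.

\begin{lem}\label{compare}
For every $\gamma>0$ there is $\epsilon>0$ with the following property. Let $(u;q_1,\dots,q_I)$ be any cloud, with defect $V$, and let $\nu$ be the law on $\Omega$ of the walker when $\eta_0$ is this cloud. Let $G$ be the set of paths for which
\begin{equation}\label{G}
\sum_y(1+|y|)^{1/4}V(y)^2h(y)\le\epsilon\quad\text{and}\quad\ip{q_i}{h}\le\tfrac12\ \text{ for all }i.
\end{equation}
Then $\nu(A)\ge\mu(A\cap G)-\gamma$ for every Borel set $A\subset\Omega$.
\end{lem}

\begin{proof}
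By approximation in the measure $\mu+\nu$, we may assume that $A$ depends on the first $M$ steps. Define $G_n\supset G$ by \eqref{G} with $h_n$ in place of $h$.

We explore the system started from the cloud in stages $n=0,\dots,M-1$. Whether $G_n$ holds is known before stage $n$. If it fails we stop, and all remaining stages produce a dummy symbol. Otherwise stage $n$ reveals
\begin{enumerate}
\item[(a)] the total number of particles met for the first time at time $n$;
\item[(b)] which of the numbered particles are among them;
\item[(c)] their trajectories from time $n$ to time $M$, listed in random order;
\item[(d)] the next step of the walker.
\end{enumerate}
These data range over a countable set. Given (a), (b) and the earlier stages, the trajectories in (c) are independent $p$-walks. The trajectories revealed so far determine $\eta_n(X_n)$, and hence the law of (d). Put
$$Z_{i,n}=\frac{\one\{i\text{ is not met before time }n\}}{1-\ip{q_i}{h_{n-1}}},$$
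and keep these variables constant after stopping. Then $Z_{i,0}=1$ and $0\le Z_{i,n}\le2$. Given the earlier stages, particle $i$ is first met at stage $n$ with probability $b_i=Z_{i,n}\ip{q_i}{k_n}$, and the number of new anonymous particles is $\Poi(\ip u{k_n})$. All these variables are conditionally independent. This describes a kernel $K$ and a law $P$.

Define a second kernel $\tilde K$ by drawing (a) from $\Poi(\lambda_n)$, where $\lambda_n=\ip\rho{k_n}$, and then drawing (b), (c), (d) with the same conditional law as under $K$. If the value of (a) is impossible under $K$, we declare all the new particles anonymous and draw (c), (d) as usual. When the data (b) are ignored, the resulting law $\tilde P$ is exactly that of the stopped exploration of the system started from $\pi$. Hence
\begin{equation}\label{reduce}
\nu(A)\ge\nu(A\cap G_{M-1})\ge\mu(A\cap G_{M-1})-\|P-\tilde P\|,
\end{equation}
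and it suffices to show that $\|P-\tilde P\|\le\gamma$.

The Hellinger distance between $K$ and $\tilde K$ equals that between the two laws of (a). Their means differ by $\ip{g_n}{k_n}$, where
$$g_n=\varphi+\sum_i(Z_{i,n}-1)q_i .$$
By Cauchy--Schwarz, $\ip{g_n}{k_n}^2\le\rho^{-1}\lambda_n\ip{g_n^2}{k_n}$ and $b_i^2\le4\ip{q_i^2}{k_n}$. Lemma \ref{poi} therefore gives
\begin{equation}\label{Bbound}
B\le\sum_n\ip{16V^2+2\rho^{-1}g_n^2}{k_n},
\end{equation}
where the sum is over the stages that are carried out. (A stage with $\lambda_n=0$ has $k_n=0$ and contributes nothing.)

We next bound $g_n$ under $P$, following the proof of Hoeffding's inequality. The formula for $b_i$ shows that each $Z_{i,n}$ is a martingale in $n$. The increments for different $i$ are conditionally independent. Consequently, for real $c_i$,
$$\prod_i\big(\cosh c_i+(Z_{i,n}-1)\sinh c_i\big)$$
is a martingale. Its initial value is at most $\exp(\sum c_i^2/2)$. By convexity and $|Z_{i,n}-1|\le1$, it dominates $\exp\sum c_i(Z_{i,n}-1)$. Take $c_i=\pm t\,q_i(y)/V(y)$ when $V(y)>0$. Doob's inequality then gives, for all $y$ and $t>0$,
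$$P\Big(\max_n\Big|\sum_i(Z_{i,n}-1)q_i(y)\Big|>tV(y)\Big)\le2e^{-t^2/2}.$$
Choose $T\ge1$, depending only on $\gamma$ and $d$, with $\sum_y2\exp(-T(1+|y|)^{1/4}/2)\le\gamma/2$, and take $t^2=T(1+|y|)^{1/4}$. With $P$-probability at least $1-\gamma/2$ we then have
$$g_n(y)^2\le4T(1+|y|)^{1/4}V(y)^2\qquad\text{for all }n\text{ and }y.$$
On this event, \eqref{Bbound} and the stopping rule give $B\le(16+8T/\rho)\epsilon$. We choose $\epsilon$ so that this bound equals $\gamma^2/16$. Lemma \ref{hell} now gives $\|P-\tilde P\|\le\gamma$.
\end{proof}

\section{Record times and ballistic paths}

To apply Lemma \ref{compare} we need paths for which $h$ is small. In this section we find such paths whenever the velocity is not zero. Record times and space-time cones were used for this model in \cite{HHSST,BHSST}. The idea of exploiting a positive upper density of records comes from Zerner's work \cite{Z} on static environments.

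\begin{lem}\label{ballistic}
Let $d\ge1$ and suppose that $\PP(X_n/n\to0)<1$. Then there are a signed coordinate vector $\ell$ and a non-zero measure $\hat\mu\le\mu$ such that $X_n/n$ converges to a non-zero limit $\hat\mu$-almost everywhere, and
\begin{equation}\label{green}
\int\sum_{n\ge0}\one\{X_n\cdot\ell=a\}\,d\hat\mu\le1\qquad\text{for every }a\in\ZZ .
\end{equation}
\end{lem}

\begin{proof}
Choose $\ell$ and $c>0$ such that $\limsup X_n\cdot\ell/n>2c$ with positive probability. Call $n$ a \emph{record} if $(X_n-X_k)\cdot\ell\ge2c(n-k)$ for all $k\le n$, and let $\chi_n$ be the indicator of this event. The running maximum of $X_n\cdot\ell-2cn$ increases only at records, and by at most $R$ each time. So with positive probability the records have positive upper density.

\emph{Step 1: the walk after a record.} Fix integers $K,L\ge1$ and a set $A\subset\Omega$ depending on the first $M$ steps. Let $J_n$ be the indicator of the event that $n$ is a record, that $\theta^{n+L}\omega\in A$, and that
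$$(X_{n+m}-X_n)\cdot\ell\ge cm-K\qquad\text{for }0\le m\le L+M.$$
For a $p$-walk $S$ from the origin put $\xi=\sup\{m:S_m\cdot\ell\ge cm-K\}$. This variable has an exponential tail, so $\delta_{K,L}=\rho\,\EE(\xi-L)^+$ tends to zero as $L\to\infty$. We claim that almost surely
\begin{equation}\label{freq}
\limsup_{N\to\infty}\frac1N\sum_{n<N}J_n\le(2RL+1)^d\mu(A)+2\delta_{K,L}.
\end{equation}

Let $\CG_n$ be generated by $X_0,\dots,X_n$ and the entire trajectories of the particles met before time $n$. Consider the space-time region
$$\Gamma_n=\{(x,n+m):m\ge L,\ (x-X_n)\cdot\ell\ge cm-K\}.$$
Suppose that $n$ is a record, and that a trajectory passes through $(X_k,k)$ with $k<n$ and visits $\Gamma_n$. Then the variable $\xi$ formed from its increments after time $k$ is at least $n-k+L$.

Let $\beta_n$ be the number of particles which are first met at some time $k<n$ and have $\xi\ge n-k+L$, where $\xi$ is computed from that time. This number is $\CG_n$-measurable. We have $\sum_{n<N}\beta_n\le\sum_{k<N}Y_k$, where $Y_k$ is the sum of $(\xi-L)^+$ over the particles first met at time $k$. Given $\CG_k$, the number of those particles is Poisson with mean at most $\rho$, and their futures are independent $p$-walks. Thus $Y_k$ is $\CG_{k+1}$-measurable, with conditional mean at most $\delta_{K,L}$ and bounded conditional variance. By the strong law for martingales,
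\begin{equation}\label{beta}
\limsup_{N\to\infty}\frac1N\sum_{n<N}\beta_n\le\delta_{K,L}\qquad\text{almost surely.}
\end{equation}

Given $\CG_n$, remove the particles met before time $n$. Replace them by \emph{ghosts}, that is, by an independent copy of the original Poisson process restricted to the trajectories which pass through some $(X_k,k)$, $k<n$. The resulting environment $\tilde\eta$ has, conditionally on $\CG_n$, the original law of $\eta$. If $n$ is a record, the expected number of ghosts visiting $\Gamma_n$ is at most $\rho\sum_{j\ge1}\PP(\xi\ge j+L)=\delta_{K,L}$.

Suppose that $J_n=1$, that $\beta_n=0$ and that no ghost visits $\Gamma_n$. Then $\eta=\tilde\eta$ on $\Gamma_n$. Hence the walker in $\tilde\eta$ which starts at $(X_{n+L},n+L)$ and uses $U_{n+L},U_{n+L+1},\dots$ has its steps in $A$. Given $\CG_n$, there are at most $(2RL+1)^d$ possible starting points, and for each fixed one this has probability $\mu(A)$. Therefore
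$$\EE(J_n|\CG_n)\le\beta_n+\delta_{K,L}+(2RL+1)^d\mu(A).$$
The variable $J_n$ is $\CG_{n+L+M}$-measurable. The martingale strong law, applied along each residue class modulo $L+M$, shows that the averages of $J_n-\EE(J_n|\CG_n)$ tend to zero. Together with \eqref{beta} this proves \eqref{freq}.

\emph{Step 2: a stationary law.} Fix a realisation in which the records have positive upper density and \eqref{freq} holds for all the countably many choices of $K,L,A$. The empirical measures of the shifts of $(\omega_n,\chi_n)_{n\ge0}$ have a weak limit point $Q$ with $Q(\chi_0=1)>0$. It is shift invariant, and we extend it to two-sided sequences, defining $X_n$ for all $n\in\ZZ$ with $X_0=0$.

By Birkhoff's theorem, $v(\omega)=\lim_{n\to\pm\infty}X_n/n$ exists $Q$-almost surely. For $n>0$, the condition $\chi_n=1$ implies $X_n\cdot\ell\ge2cn$ almost surely, because this property passes to weak limits. By Poincar\'e recurrence, $v\cdot\ell\ge2c$ almost surely on $\{\chi_0=1\}$. Hence, for some $K$, the event
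$$E=\{\chi_0=1,\ X_m\cdot\ell\ge cm-K\text{ for all }m\ge0\}$$
has $Q(E)>0$. Choose $L$ with $2\delta_{K,L}<Q(E)$. By \eqref{freq},
\begin{equation}\label{Qbound}
Q(E\cap\theta^{-L}A)\le(2RL+1)^d\mu(A)+2\delta_{K,L}
\end{equation}
whenever $A$ depends on finitely many steps. By approximation the same holds for all Borel sets $A\subset\Omega$.

Let $Q_+$ be the restriction of $Q$ to the invariant set $\{v\cdot\ell>0\}$, which contains $E$ up to a null set. The marginal of $Q_+$ on $\Omega$ is not singular to $\mu$. Otherwise it would be carried by a set $A$ with $\mu(A)=0$, and \eqref{Qbound} would give $Q(E)\le2\delta_{K,L}$.

\emph{Step 3: occupation times.} Put $\Lambda_n=\#\{m\in\ZZ:X_m\cdot\ell=X_n\cdot\ell\}$. This is finite $Q_+$-almost everywhere, so $Q'=\Lambda_0^{-1}Q_+$ is equivalent to $Q_+$. By shift invariance,
$$\int\sum_{n\in\ZZ}\one\{X_n\cdot\ell=a\}\,dQ'=\int\sum_{n\in\ZZ}\frac{\one\{X_{-n}\cdot\ell=-a\}}{\Lambda_{-n}}\,dQ_+\le1,$$
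since the last sum is $0$ or $1$. We take $\hat\mu$ to be the minimum of $\mu$ and the marginal of $Q'$ on $\Omega$.
\end{proof}

\begin{lem}\label{hit}
Let $d\ge2$ and let $\hat\mu$ be as in Lemma \ref{ballistic}. Then
$$\int h(y)\,d\hat\mu\le C(1+|y|)^{-1/2},$$
and $h(y)\to0$ as $|y|\to\infty$ for $\hat\mu$-almost every path.
\end{lem}

\begin{proof}
Since $|y|\le Rn+|X_n-y|$, the bound \eqref{heat} gives
\begin{equation}\label{hsum}
h(y)\le\sum_np_n(X_n-y)\le\sum_n\frac C{1+|y|+|X_n-y|^2}.
\end{equation}
By \eqref{green}, the integral of the right side is at most $C\sum_{a\in\ZZ}(1+|y|+a^2)^{-1}\le C(1+|y|)^{-1/2}$.

Now fix a path with $X_n/n\to v\ne0$ and a number $0<t<1/2$, and let $|y|$ be large. If $|X_n-y|\le t|y|$, then $n|v|$ lies between $(1-2t)|y|$ and $(1+2t)|y|$. These indices contribute at most $Ct/|v|+o(1)$ to \eqref{hsum}. The other indices $n\le4|y|/|v|$ contribute $O(t^{-2}|y|^{-1})$. For $n>4|y|/|v|$ we have $|X_n-y|\ge n|v|/2$, and the contribution is $O(|y|^{-1})$. Let $|y|\to\infty$ and then $t\to0$.
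\end{proof}

\section{Uniqueness of the velocity}

We can now prove the law of large numbers.

\begin{thm}\label{main}
Let $d\ge1$ and $\rho>0$, and assume \eqref{ell}. Then there is a deterministic $v\in\RR^d$ such that $X_n/n\to v$ $\PP$-almost surely.
\end{thm}

\begin{proof}
If $X_n/n\to0$ almost surely there is nothing to prove. Otherwise let $\hat\mu$ be given by Lemma \ref{ballistic}.

\emph{The case $d\ge2$.} We show that every shift-invariant Borel set $A\subset\Omega$ with $\hat\mu(A)>0$ has $\mu(A)=1$. The theorem follows: choose $v$ in the support of the distribution of $\lim X_n/n$ under $\hat\mu$, and let $A$ be the event that the limit exists and lies in a given neighbourhood of $v$.

Put $\gamma=\hat\mu(A)/3$ and take $\epsilon$ from Lemma \ref{compare}. Given $\CF_N$, the configuration $\eta_{N+s}$ seen from the point $x_*=X_N+se_0$ is a cloud with defect $V_{N,s}(x_*+\cdot)$. Let $\nu_{N,s}$ and $G_{N,s}$ be the law and the set which Lemma \ref{compare} associates with this cloud. With probability $\kappa^s$, independently of $\CF_N$ and of the particles, we have $U_N,\dots,U_{N+s-1}\le\kappa$. In that case $X_{N+s}=x_*$. Since $A$ is invariant and $\mu\geq\hat\mu$,
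\begin{equation}\label{lower}
\PP(A|\CF_N)\ge\kappa^s\nu_{N,s}(A)\ge\kappa^s\big(2\gamma-\hat\mu(G_{N,s}^c)\big).
\end{equation}

We estimate $\hat\mu(G_{N,s}^c)$. Fix $r>2$ so that the exponent conjugate to $r/2$ is $5d$. By Lemma \ref{hit} and the inequalities of Markov and H\"older, the first condition in \eqref{G} fails on a set of $\hat\mu$-measure at most
$$\frac C\epsilon\sum_y(1+|y|)^{-1/4}V_{N,s}(x_*+y)^2\le\frac C\epsilon\|V_{N,s}\|_r^2 .$$
By Lemma \ref{memory}, this tends to zero in probability as $s\to\infty$, uniformly in $N$. For the second condition, every law $q_i$ in our cloud is bounded by $\|p_s\|_\infty\le C/s$. Hence
$$\ip{q_i}h\le\frac14+\frac Cs\,\#\{y:h(y)>1/4\}.$$
By Lemma \ref{hit} the last set is finite $\hat\mu$-almost everywhere. So the second condition fails on a set whose $\hat\mu$-measure tends to zero as $s\to\infty$, uniformly in $N$ and in the cloud.

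Given $t>0$, we can therefore fix $s$ such that, by \eqref{lower},
$$\PP\big(\PP(A|\CF_N)\ge\kappa^s\gamma\big)\ge1-t\qquad\text{for all }N.$$
By martingale convergence $\PP(A|\CF_N)\to\one_A$ almost surely. Thus $\mu(A)\ge1-t$, and $t$ was arbitrary.

\emph{The case $d=1$.} By Lemma \ref{ballistic}, $X_n/n$ converges with positive probability. It is thus enough to show that $\liminf X_n/n$ and $\limsup X_n/n$ are almost surely constant. By reflection we need only treat the first. We use a crossing argument in the spirit of Zerner and Merkl \cite{ZM}.

We may assume that $\CR$ has at least two elements. Let $g\ZZ$, $g\ge1$, be the group generated by $\CR-\CR$. There is $L$ such that any two sites at distance at most $2R$ which are congruent modulo $g$ can reach a common site in exactly $L$ steps each.

Let $b\in\RR$ and suppose that $A=\{\liminf X_n/n>b\}$ has positive probability. Let $f(x,n)$ be the probability of $A$, given $\eta$, for a walker started at $(x,n)$. By martingale convergence, $f(X_n,n)\to\one_A$ almost surely. Call $(x,n)$ \emph{good} if, with positive probability given $\eta$, the walker started there belongs to $A$ and has $f>1-\kappa^L/2$ along its whole path. Some point is good with positive probability, and by stationarity so is $(0,0)$. The environment is ergodic under translation by $g$, since it is built from independent, identically distributed families of particles indexed by their initial sites. So almost surely there are infinitely many good points $(x,0)$ with $x<0$, $x\in g\ZZ$.

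From each of them there is a path $(y_n)$ with steps in $\CR$, with $\liminf y_n/n>b$, and with $f(y_n,n)>1-\kappa^L/2$ for all $n$. On $A^c$ there is a first time $n$ at which $y_n\ge X_n$. Then $n\ge|x|/(2R)$, and $y_n-X_n$ is an element of $g\ZZ\cap[0,2R]$. Let $z$ be reachable in $L$ steps from both $y_n$ and $X_n$. By \eqref{ell},
$$1-f(y_n,n)\ge\kappa^L\big(1-f(z,n+L)\big),\qquad f(X_n,n)\ge\kappa^Lf(z,n+L).$$
Hence $f(z,n+L)\ge1/2$ and $f(X_n,n)\ge\kappa^L/2$. On $A^c$ this happens at arbitrarily large times, whereas $f(X_n,n)\to0$ there. We conclude that $\PP(A)=1$. As $b$ was arbitrary, $\liminf X_n/n$ is constant.
\end{proof}

\begin{remark}
For $d\ge2$ the proof uses \eqref{ell} only for the single step $e_0$. The theorem therefore holds in these dimensions as soon as $\inf_j\alpha(j,e_0)>0$ for some $e_0\in\CR$.
\end{remark}

\begin{ex}
Let the walker use one nearest-neighbour step law on occupied sites and another on empty sites, both strictly positive, with drifts in opposite directions. Theorem \ref{main} applies at all densities, including those where the two drifts nearly balance. For $d=1$ it covers the exceptional densities of \cite{HKT,CKR} for the Poisson environment.
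\end{ex}

\begin{remark}
The proof gives no rate of convergence and does not decide whether $v=0$. Section 3 relies on the independence of the particles, and we make no claim for interacting environments such as the exclusion process.
\end{remark}

\section{Existence of an absolutely continuous invariant measure}\noindent
The environment seen from the walker is the Markov chain $\zeta_n=\eta_n(X_n+\cdot)$. In general $\pi$ is not invariant for it. When $d\ge3$, Lemma \ref{memory} shows that the defect is small in $\ell^2$, and we can compare the whole configuration with $\pi$. We then obtain an invariant measure by an argument of the kind introduced by Kozlov \cite{K}.

\begin{thm}\label{exist}
Let $d\ge3$ and $\rho>0$, and assume \eqref{ell}. The chain $(\zeta_n)$ has exactly one invariant probability $\pi_*\ll\pi$. It is equivalent to $\pi$, and
$$v=\int\sum_{e\in\CR}e\,\alpha(\zeta(0),e)\,d\pi_*(\zeta).$$
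\end{thm}

\begin{proof}
Let $(u;q_1,\dots,q_I)$ be the cloud describing $\eta_{N+s}$ given $\CF_N$, and let $\sigma$ be its law. The update rule gives $\rho-u\le\rho\sum_{k>s}\|p_k\|_\infty$. So for large $s$ we have $u\ge\rho/2$ and
$$t_i:=\sum_y\frac{q_i(y)^2}{u(y)}\le\frac{2\|q_i\|_2^2}\rho\le1 .$$

Take the Poisson field of intensity $u$ as reference measure. Adding one particle with law $q_i$ gives the density $F=\sum_y\eta(y)q_i(y)/u(y)$. Adding instead a Poisson field of intensity $q_i$ gives the density $F'=e^{-1}\prod_y(1+q_i(y)/u(y))^{\eta(y)}$. The expectations of $F^2$ and $FF'$ both equal $1+t_i$, and that of $(F')^2$ is $e^{t_i}$. The two laws are therefore at distance at most $\frac12(e^{t_i}-1-t_i)^{1/2}\le t_i/2$.

We replace the numbered particles by Poisson fields one at a time. The result is a Poisson field of intensity $\rho+\varphi$, whose affinity with $\pi$ is at least $\exp(-\|\varphi\|_2^2/2\rho)$. Thus
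$$\|\sigma-\pi\|\le\rho^{-1}\|V_{N,s}\|_2^2+\rho^{-1/2}\|V_{N,s}\|_2 .$$
By Lemma \ref{memory}, $\EE\|\sigma-\pi\|\le Cs^{-1/4}$. Now $X_N$ is $\CF_N$-measurable, $|X_{N+s}-X_N|\le Rs$, and $\pi$ is translation invariant. For every measurable set $A$ of configurations it follows that
$$\PP(\zeta_{N+s}\in A)\le(2Rs+1)^d\pi(A)+Cs^{-1/4}.$$
We also have $\PP(\zeta_n\in A)\le(2Rn+1)^d\pi(A)$ for each $n$. Hence the laws of the $\zeta_n$ have uniformly integrable densities with respect to $\pi$.

The chain acts on densities by a positive, integral-preserving operator $\mathcal L$ on $L^1(\pi)$. By the Dunford--Pettis theorem, the averages $N^{-1}\sum_{n<N}\mathcal L^n1$ have a weak limit point. It is the density of an invariant probability $\pi_*$. The formula for $v$ follows by passing to the limit in $\EE X_N/N$.

Let $\mathcal L_0$ be the corresponding operator for a walker which always takes the step $e_0$. It preserves $\pi$. It is also mixing, because the expected number of particles lying in a given finite set at time $0$ and in any translate of that set at time $n$ tends to zero. If $f\ge0$ is non-zero and $\mathcal Lf=f$, then $f\ge\kappa^n\mathcal L_0^nf$, so
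$$0=\int_{\{f=0\}}\mathcal L_0^nf\,d\pi\longrightarrow\pi(f=0)\int f\,d\pi .$$
Thus $f>0$ almost everywhere, which proves equivalence. Finally, let $f$ and $f'$ be invariant probability densities. Then $\mathcal L(f-f')^\pm\ge(f-f')^\pm$ with equal integrals, so both functions $(f-f')^\pm$ are invariant. They cannot both be positive almost everywhere, so one of them vanishes, and $f=f'$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BV} S. A. Bethuelsen and F. V\"ollering, \emph{Random walks on random walks: non-perturbative results in high dimensions}, arXiv preprint, 2024.

\bibitem{BHSST} O. Blondel, M. R. Hil\'ario, R. S. dos Santos, V. Sidoravicius and A. Teixeira, \emph{Random walk on random walks: higher dimensions}, Electron. J. Probab. \textbf{24} (2019).

\bibitem{CKR} G. Conchon-Kerjan, D. Kious and P.-F. Rodriguez, \emph{Sharp threshold for the ballisticity of the random walk on the exclusion process}, arXiv preprint, 2024.

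\bibitem{HHSST} M. R. Hil\'ario, F. den Hollander, R. S. dos Santos, V. Sidoravicius and A. Teixeira, \emph{Random walk on random walks}, Electron. J. Probab. \textbf{20} (2015).

\bibitem{HKT} M. R. Hil\'ario, D. Kious and A. Teixeira, \emph{Random walk on the simple symmetric exclusion process}, Comm. Math. Phys. \textbf{379} (2020), 61--101.

\bibitem{HKS} F. den Hollander, H. Kesten and V. Sidoravicius, \emph{Random walk in a high density dynamic random environment}, Indag. Math. \textbf{25} (2014), 785--799.

\bibitem{JS} J. Jacod and A. N. Shiryaev, \emph{Limit theorems for stochastic processes}, 2nd ed., Springer, 2003.

\bibitem{JOP} A. Johansson, A. \"Oberg and M. Pollicott, \emph{Countable state shifts and uniqueness of $g$-measures}, Amer. J. Math. \textbf{129} (2007), 1501--1511.

\bibitem{KLS} Yu. M. Kabanov, R. Sh. Liptser and A. N. Shiryaev, \emph{On the variation distance for probability measures defined on a filtered space}, Probab. Theory Related Fields \textbf{71} (1986), 19--35.

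\bibitem{K} S. M. Kozlov, \emph{The method of averaging and walks in inhomogeneous environments}, Russian Math. Surveys \textbf{40} (1985), 73--145.

\bibitem{LC} L. Le Cam, \emph{An approximation theorem for the Poisson binomial distribution}, Pacific J. Math. \textbf{10} (1960), 1181--1197.

\bibitem{Z} M. P. W. Zerner, \emph{A non-ballistic law of large numbers for random walks in i.i.d. random environment}, Electron. Comm. Probab. \textbf{7} (2002), 191--197.

\bibitem{ZM} M. P. W. Zerner and F. Merkl, \emph{A zero-one law for planar random walks in random environment}, Ann. Probab. \textbf{29} (2001), 1716--1732.

\end{thebibliography}
\end{document}
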